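# Hyperbolic embeddings of moduli spaces of polarized manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a normal quasi-projective variety carrying a smooth family of polarized manifolds with semi-ample canonical bundle and quasi-finite moduli map. We prove that $V$ is hyperbolically embedded in a projective compactification. In particular, $V$ is Kobayashi hyperbolic. For canonically polarized manifolds one can use the KSBA compactification, which answers a question of Deng, Lu, Sun and Zuo. The main new tool is a Schwarz lemma for pluricanonical forms whose constant depends only on the dimension.

## 1. Introduction

A *family* is a smooth projective morphism with connected fibres of dimension $n\ge1$. We write $\mathbb D$ for the unit disc and $d_V$ for the Kobayashi pseudodistance.

A dense open subset $V$ of a compact complex space $V^*$ is *hyperbolically embedded* if $x_j\to x$, $y_j\to y$ in $V^*$ and $d_V(x_j,y_j)\to0$ imply $x=y$. This property implies Kobayashi hyperbolicity, the big Picard theorem and algebraic hyperbolicity. Borel [Bor] proved it for torsion-free arithmetic quotients of bounded symmetric domains in their Baily–Borel compactifications.

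### Previous results

Let $P_h$ be Viehweg's moduli space of polarized manifolds with semi-ample canonical bundle, with polarizations taken up to numerical equivalence. Let $V$ carry a family whose moduli map $V\to P_h$ is quasi-finite.

* Brody hyperbolicity of $V$ was proved by Viehweg–Zuo [VZ] for canonically polarized fibres, by Popa–Taji–Wu [PTW] for fibres of general type, and by Deng [D1] in general.
* Kobayashi hyperbolicity was proved for effectively parametrized families whose fibres are canonically polarized or Ricci-flat (To–Yeung [TY1, TY2]; see also [BPW, Sch]) or minimal of general type [D1]. In general it was known only modulo an unspecified proper subvariety [D1].
* Deng [D2] and Deng–Lu–Sun–Zuo [DLSZ] proved the big Picard theorem. The latter paper also proves algebraic hyperbolicity and *meromorphic* extension across normal crossing divisors.
* Javanpeykar–Lu–Sun–Zuo [JLSZ] proved finiteness of pointed maps to $V$ for base points outside a proper subvariety.
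* Bakker–Filipazzi–Mauri–Tsimerman [BFMT] constructed Baily–Borel compactifications, with an extension property, for period images and Calabi–Yau moduli.

The authors of [DLSZ] present their results as evidence that $V$ is hyperbolically embeddable. They ask in particular whether the KSBA compactification gives a hyperbolic embedding [DLSZ, Question 1.2]. We prove both statements.

### New results

**Theorem A.** *Let $V$ be a normal quasi-projective variety and $f:X\to V$ a family whose fibres have good minimal models. There are a morphism $\Phi:V\to\mathbb P^M$ and a constant $C$ such that:*

1. *$\operatorname{dist}_{FS}(\Phi(x),\Phi(y))\le C\,d_V(x,y)$ for all $x,y\in V$;*
2. *$\Phi$ contracts an irreducible algebraic curve if and only if $f$ is birationally isotrivial over it.*

**Corollary B.** *Suppose in addition that $f$ is not birationally isotrivial over any curve. This holds if the fibres have semi-ample canonical bundle and $V\to P_h$ is quasi-finite. Then $V$ is hyperbolically embedded in a projective compactification $V^*$. In particular:*

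1. *$V$ is Kobayashi hyperbolic;*
2. *every holomorphic map $(\mathbb D^*)^a\times\mathbb D^b\to V$ extends holomorphically to $\mathbb D^{a+b}\to V^*$;*
3. *for every pointed variety $(T,t)$ and every $v\in V$, there are only finitely many morphisms $(T,t)\to(V,v)$.*

**Theorem C.** *Let $\overline M$ be the KSBA compactification of the moduli space of canonically polarized manifolds with a fixed Hilbert polynomial. Fix a projective embedding of $\overline M$.*

1. *There is a constant $C$ such that the moduli map $\mu:\mathbb D\to\overline M$ of every family of such manifolds satisfies $|\mu'(t)|_{FS}\le C/(1-|t|^2)$.*
2. *The moduli map of every such family over $(\mathbb D^*)^a\times\mathbb D^b$ extends holomorphically to $\mathbb D^{a+b}\to\overline M$.*
3. *Let a projective variety $Y$ carry a generically smooth KSBA stable family with finite moduli map $Y\to\overline M$. Then the locus of smooth fibres is hyperbolically embedded in $Y$.*

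For an $m$-canonical form $s$ on a compact complex manifold, put $N(s)=\int|s|^{2/m}$. The results above rest on the following inequality, which needs no hypothesis on the fibres or on the variation.

**Theorem D (Schwarz lemma).** *Let $f:X\to\mathbb D$ be a family of relative dimension $n$, and let $s\not\equiv0$ be a holomorphic section of $\omega_{X/\mathbb D}^m$. Then*
$$\log N(s_t)-\frac{n(n+1)}2\log(1-|t|^2)$$
*is subharmonic.*

For $n=1$, the universal elliptic curve shows that the constant is sharp.

**Outline.** Theorem D (§2) bounds the curvature of a natural metric on $\lambda=\det f_*\omega^m$ along every disc. We show that $\lambda$ extends to a semiample bundle (§3), and we determine the singularities of its metric up to bounded factors (§4). These singularities descend to the variety on which $\lambda$ is ample (§5). Jensen's formula then bounds the derivative of every disc (§6).

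Quoted results are labelled (F1)–(F6). The b-semiampleness theorem of the preprint [BFMT] is needed only when the fibres are not of general type.

**Notation.** We write $\lesssim$ and $\asymp$ for comparison up to positive constants. Let $T$ be a closed algebraic subset of a projective variety, cut out by forms $P_i$ of a common degree $b$ with $\sum|P_i(z)|^2\le|z|^{2b}$. Put
$$\ell_T=1-\log\frac{\sum|P_i(z)|^2}{|z|^{2b}}\ \ge1 .$$
By the Łojasiewicz inequality, $\ell_T\asymp1+|\log\operatorname{dist}(\cdot,T)|$, and $\ell_\emptyset\asymp1$. For a morphism $g$ of projective varieties,
$$\ell_{g^{-1}T}\asymp\ell_T\circ g,\qquad \ell_{T\cup T'}\asymp\max(\ell_T,\ell_{T'}),\qquad \ell_{T\cap T'}\asymp\min(\ell_T,\ell_{T'}).\tag{1.1}$$

## 2. Proof of Theorem D

We use the cyclic covers and comparison maps of [VZ], together with weighted iterates of the Higgs field as in [TY1, Sch, D1]. The new point is to apply the maximum principle on the space of *all* pluricanonical forms. The idea of varying the form goes back to Kawamata [Ka1].

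By exhausting $\mathbb D$ with smaller discs, we may assume that the family is defined over a larger disc $\mathbb D'$. By invariance of plurigenera [Siu], the total space $E$ of $f_*\omega^m$ is $\mathbb D'\times\mathbb C^r$, with fibres $H^0(X_t,mK_{X_t})$.

Over the complement of the zero section of $E$, consider the hypersurface $\{\zeta^m=s(x)\}$ in the total space of the relative canonical bundle. Let $\tilde X$ be a functorial resolution of it. The resolution is equivariant for the action $(s,\zeta)\mapsto(c^ms,c\zeta)$ of $\mathbb C^*$, and it is an isomorphism where $s(x)\neq0$.

Shrink $\mathbb D'$ slightly. By generic smoothness there is a nonzero holomorphic function $\delta(t,s)$, a homogeneous polynomial of degree $D\ge1$ in $s$, such that $\tilde X$ is smooth over $E^\circ=\{\delta\ne0\}$. We may also assume that for $e=(t,s)\in E^\circ$ the fibre $\varpi:\tilde X_e\to X_t$ resolves the cyclic cover defined by $s$. This fibre may be disconnected.

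The section $\zeta$ of $\varpi^*K_{X_t}$ defines a holomorphic $n$-form $\eta=s^{1/m}$ on $\tilde X_e$. Thus $\eta$ is a section of the top Hodge bundle of the primitive cohomology of $\tilde X\to E^\circ$. Along a local holomorphic section $t\mapsto(t,s(t))$ of $E^\circ$, let $\theta$ be the Higgs field evaluated on $\partial_t$. Using the Hodge norm, put
$$h_k=|\theta^k\eta|^2 .$$
Then $h_0=mN(s)$ and $h_{n+1}=0$.

**Lemma 2.1.** *The number $h_k$ depends only on the point $(t,s(t))$, not on the section through it. On $E^\circ\cap\{|t|\le1\}$ we have $h_k\lesssim h_0$.*

*Proof.* Tensor the exact sequences
$$0\to\Omega^{p-1}_{X/\mathbb D'}\xrightarrow{dt\wedge}\Omega^p_X\to\Omega^p_{X/\mathbb D'}\to0$$
with $\omega_{X/\mathbb D'}^{-1}$. Applying the connecting maps repeatedly to the section $1$ gives classes
$$\xi_k\in H^k\big(X,\Omega_{X/\mathbb D'}^{n-k}\otimes\omega_{X/\mathbb D'}^{-1}\big).$$
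Fix smooth Dolbeault representatives $a_k$ of these classes.

Pull-back followed by multiplication by $\zeta$ maps the twisted sequences to the untwisted sequences of the family of covers over the chosen section. By Griffiths' theorem, the connecting maps of the latter are $\pm\theta$. Hence $\pm\theta^k\eta$ is the class of the smooth $\bar\partial$-closed form $\beta_k=\zeta\,\varpi^*a_k$ on $\tilde X_e$. This proves the first claim.

Fix a fibrewise Kähler form $\omega$ on $X$ and a Kähler form $\omega'$ on $\tilde X_e$, and put $\omega_\epsilon=\varpi^*\omega+\epsilon\omega'$. Let $\alpha$ be the $\omega_\epsilon$-harmonic representative of $[\beta_k]$. Norms of forms decrease when the metric increases, so
$$h_k=\Big|\int\alpha\wedge\bar\alpha\Big|\le\|\alpha\|_{\omega_\epsilon}^2\le\|\beta_k\|^2_{\omega_\epsilon}\le\int_{\tilde X_e}\varpi^*\big(|s|_\omega^{2/m}|a_k|^2_\omega\big)\,dV_{\omega_\epsilon}.$$
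Letting $\epsilon\to0$ gives $h_k\lesssim\sup_{|t|\le 1}|a_k|^2_\omega\cdot h_0$. ∎

Write $\partial\bar\partial$ for $\partial^2/\partial t\,\partial\bar t$, and let $D'$ be the $(1,0)$-part of the Chern connection. For a holomorphic section $v$ of a Hodge bundle, Griffiths' curvature formula gives
$$\partial\bar\partial\log|v|^2\ge\frac{|\theta^*v|^2-|\theta v|^2}{|v|^2},$$
with equality where $D'v=0$. By Cauchy–Schwarz, $|\theta^*\theta^k\eta|^2h_{k-1}\ge h_k^2$. Therefore
$$\partial\bar\partial\log h_k\ge\frac{h_k}{h_{k-1}}-\frac{h_{k+1}}{h_k}\qquad(k\ge1,\ h_k>0),\tag{2.1}$$
$$\partial\bar\partial\log h_0\ge-\frac{h_1}{h_0},\qquad\text{with equality where }D'\eta=0.\tag{2.2}$$

**Lemma 2.2.** *Through every $e=(t_0,s_0)\in E^\circ$ there is a local section along which $D'\eta(t_0)=0$.*

*Proof.* Along the constant section, $D'\eta(t_0)$ lies in the same $\mu_m$-eigenspace as $\eta$. So it equals $g\eta$ for a meromorphic function $g$ on $X_{t_0}$ with $\int|g|^2|s_0|^{2/m}<\infty$. Along each prime divisor, this integrability gives $\operatorname{ord}g+\frac1m\operatorname{ord}s_0>-1$. Hence $\sigma=gs_0$ is a holomorphic $m$-canonical form.

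Now differentiate along the line $u\mapsto(t_0,s_0+u\sigma)$. Locally on $\tilde X_e^\circ=\{s_0\ne0\}$ we have $\eta_u=(1+ug)^{1/m}\eta$. Integrating over compact cycles shows that the Gauss–Manin derivative $\nabla_u\eta$ and the class of $g\eta/m$ agree in $H^n(\tilde X_e^\circ,\mathbb C)$. By mixed Hodge theory, classes in the kernel of $H^n(\tilde X_e)\to H^n(\tilde X_e^\circ)$ have zero $(n,0)$-part. The $(n,0)$-part of $\nabla_u\eta$ is $D'_u\eta$, so $D'_u\eta=g\eta/m$.

The section $s(t)=s_0-m(t-t_0)\sigma$ therefore has the required property. ∎

Put $\rho=(1-|t|^2)^{-2}$, so that $\partial\bar\partial\log\rho=2\rho$. Set
$$b_1=\frac{n(n+1)}2,\qquad b_k=n(n+1)-k(k-1)\quad(2\le k\le n+1).$$
Then $2b_1-b_2=2$, $b_k-b_{k+1}=2k$ for $2\le k\le n$, and $b_{n+1}=0$. On $E^\circ\cap\{|t|<1\}$ define
$$Q_k=\frac1\rho\Big(\frac{h_k}{b_1\cdots b_k\,h_0}\Big)^{1/k},\qquad Q=\max_{1\le k\le n}Q_k,\qquad\chi=\frac{|\delta|^2}{N(s)^{mD}}.$$
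These functions are invariant under scaling of $s$. The function $\chi$ is continuous on $\overline{\mathbb D}\times\mathbb P^{r-1}$, and $Q\lesssim\rho^{-1}$ by Lemma 2.1.

We claim that $Q\le1$. Let $\epsilon>0$. Unless $Q\equiv0$, the function $Q\chi^\epsilon$ attains a positive maximum at a point $e\in E^\circ$ with $|t|<1$. Choose $k$ with $Q(e)=Q_k(e)$. At $e$ we then have
$$\frac{h_k}{h_{k-1}}\ge b_kQ\rho,\qquad\frac{h_{k+1}}{h_k}\le b_{k+1}Q\rho .$$
Restrict to the section through $e$ given by Lemma 2.2. Along it, $\log(Q_k\chi^\epsilon)$ has a local maximum at $e$. By (2.2), at that point $\partial\bar\partial\log h_0=-h_1/h_0$, and so $\partial\bar\partial\log\chi\ge0$. Using (2.1),
$$0\ge\frac{h_k}{h_{k-1}}-\frac{h_{k+1}}{h_k}+\frac{h_1}{h_0}-2k\rho\ge2k\rho\,(Q(e)-1).$$
For the last inequality, use $2b_1-b_2=2$ when $k=1$, and discard $h_1/h_0$ when $k\ge2$. Thus $Q\chi^\epsilon\le(\max\chi)^\epsilon$ everywhere. Letting $\epsilon\to0$ proves the claim.

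In particular $h_1/h_0\le b_1\rho$. Suppose $\delta(t,s_t)\not\equiv0$. By (2.2), the function in Theorem D is subharmonic outside a discrete set. Since $N(s_t)$ is continuous, it is subharmonic everywhere. An arbitrary section is a locally uniform limit of such sections, which finishes the proof. ∎

## 3. Semiampleness of the determinant

We use the following results.

**(F1) Semistable reduction** [ALT, §4]. A morphism of smooth varieties with snc boundaries is *semistable* if in local coordinates it reads $t_i=\prod_{j\in A_i}x_j$, with disjoint nonempty sets $A_i$. Here the boundaries are unions of coordinate hyperplanes, and the morphism is smooth away from the boundary of the base. Every fibration of projective varieties becomes semistable after an alteration of the base and a modification of the total space. If the generic fibre is smooth and a given divisor is snc on it, one can leave the generic fibre unmodified and include the preimage of that divisor in the boundary.

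**(F2) Local stability** [Kol, Chapter 4]. A morphism $p:(Z,\Delta)\to W$ is *locally stable* if it is flat with slc fibres and $K_{Z/W}+\Delta$ is $\mathbb Q$-Cartier. It is *stable* if this divisor is also $p$-ample. Let $W$ be smooth, $Z$ normal and $p$ projective. Then $p$ is locally stable if and only if $(Z,\Delta+p^*\Sigma)$ is lc for every snc divisor $\Sigma$. For local stability near $w\in W$, it suffices to check one $\Sigma$ that has $w$ as a zero-dimensional stratum.

**(F3) Moduli of stable pairs** [Kol, KP, PX]. Stable pairs of fixed dimension, volume and rational coefficients form a proper Deligne–Mumford stack with projective coarse space. For sufficiently divisible $m$, the bundle $\det p_*\mathcal O(m(K_{Z/W}+\Delta))$ descends to an ample $\mathbb Q$-line bundle on that space.

**(F4) Canonical bundle formula** [Amb, BFMT]. Let $g:X\to Z$ be a fibration of normal projective varieties, with $X$ klt and $K_X\sim_{\mathbb Q}g^*D$. On a sufficiently high resolution $Z'\to Z$, the pull-back of $D$ is $\mathbb Q$-linearly equivalent to $K_{Z'}+B'+M'$, where $M'$ is semiample. The coefficient of a prime divisor in $B'$ is one minus the log canonical threshold over its generic point. The push-forward of $B'$ to $Z$ is effective.

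### Models

Let $f:X\to V$ be as in Theorem A. Compactify it and apply (F1). The resulting semistable morphism has a relative good minimal model ([HX], [Fuj, Theorem 3.3]). This model is locally stable by (F2), because a relative minimal model program preserves log canonicity of the pairs appearing there.

Apply (F1) again, now to a log resolution of this model together with its exceptional divisor. We obtain a smooth projective alteration $W$ of a compactification of $V$, and morphisms
$$X'\xrightarrow{\ q\ }X^{\min}\xrightarrow{\ g\ }Z\xrightarrow{\ p\ }W.$$
The composite $f':X'\to W$ is semistable, and $q$ is birational. The morphism $X^{\min}\to W$ is the base change of the minimal model, so it is locally stable. The morphism $g$ is the relative Iitaka fibration, so $K_{X^{\min}/W}\sim_{\mathbb Q}g^*L$ with $L$ $p$-ample.

Write $K_{X'}=q^*K_{X^{\min}}+F$. The exceptional divisor $F$ is supported in the boundary of $X'$. It is effective: for horizontal components this holds because the generic fibre of $X^{\min}$ is canonical, and for vertical components it follows from (F2) with $\Sigma$ the boundary of $W$. So for sufficiently divisible $m$,
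$$E_m:=f'_*\omega^m_{X'/W}=p_*\mathcal O_Z(mL),$$
and $f'^*E_m$ generates $\omega_{X'/W}^m(-mF)$.

Let $W^0\subset W$ be the preimage of $V$. By birational invariance and invariance of plurigenera, $E_m|_{W^0}$ is the pull-back of $f_*\omega^m_{X/V}$.

**Proposition 3.1.** *The morphism $p$ is flat with reduced fibres. For all sufficiently divisible $m$, the sheaf $E_m$ is locally free and commutes with base change, and $\lambda_m=\det E_m$ is semiample.*

*Proof.* Fix $w\in W$ and an snc divisor $\Sigma$ having $w$ as a zero-dimensional stratum. Apply (F4), choosing $Z'$ so that $B'$ and the pull-back $\Sigma'$ of $\Sigma$ together have snc support. Since $(X^{\min},g^*p^*\Sigma)$ is lc, the coefficients of $B'+\Sigma'$ are at most one.

Choose a general effective $\mathbb Q$-divisor $H'\sim_{\mathbb Q}M'$ with small coefficients, and let $\Delta$ be the push-forward of $B'+H'$ to $Z$. Then
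$$\Delta\ge0,\qquad K_{Z/W}+\Delta\sim_{\mathbb Q}L,\qquad(Z,\Delta+p^*\Sigma)\text{ is lc}.$$
If the fibres are of general type, simply take $\Delta=0$.

By (F2), $(Z,\Delta)\to W$ is stable over a Zariski neighbourhood $U$ of $w$. Finitely many such sets $U$ cover $W$. Together with Serre vanishing, this proves everything except semiampleness.

By (F3), there is an alteration $\tau:W'\to W$, with $W'$ smooth and projective, such that the pulled-back stable family over $\tau^{-1}U$ extends to a stable family $p^s:(Z^s,\Delta^s)\to W'$. Put
$$E^s=p^s_*\mathcal O\big(m(K_{Z^s/W'}+\Delta^s)\big).$$
We claim that the isomorphism $E^s\simeq\tau^*E_m$ over $\tau^{-1}U$ extends to an inclusion $E^s\subset\tau^*E_m$. This is a version of the minimizing property of stable models (compare [WX]).

It suffices to check the claim at the generic point of a prime divisor $\{t=0\}\subset W'$. Let $\sigma$ be a local section of $E^s$, and let $\Xi$ be a component of $\{t=0\}$ in $Z\times_WW'$. The fibres of $p$ are reduced. So at the generic point of $\Xi$, the projection to $W'$ is smooth and $\operatorname{ord}_\Xi t=1$.

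The pair $(Z^s,\Delta^s+\operatorname{div}t)$ is lc, and $\Xi$ is a divisor over $Z^s$. Hence the absolute $m$-canonical form $\sigma\otimes(\frac{dt}t\wedge dt_2\wedge\cdots)^{m}$ has a pole of order at most $m$ along $\Xi$. Equivalently, $\sigma$ is regular along $\Xi$ as a relative $m$-canonical form. The pull-back of $\Delta$ is effective, so $\sigma$ is also regular along $\Xi$ as a section of $mL$. This proves the claim.

Since $\det E^s$ is semiample, some power of $\tau^*\lambda_m$ has no base point on $\tau^{-1}(w)$. Its sections descend to the Stein factorization of $\tau$. Choose a section that vanishes nowhere on the finite fibre over $w$. Its norm is a section of a power of $\lambda_m$ that is nonzero at $w$. The same argument applies at every point of $U$. ∎

## 4. The growth of the metric

Fix a sufficiently divisible $m\ge3$, and write $E=E_m$, $\lambda=\lambda_m$ and $r=\operatorname{rk}E$.

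Let $\sigma_1,\dots,\sigma_r$ be a local frame of $E$ and $e=\sigma_1\wedge\dots\wedge\sigma_r$. As in Viehweg's fibre product trick,
$$\det e:=\det\big(\sigma_i(x^\nu)\big)_{1\le i,\nu\le r}$$
is an $m$-canonical form on the $r$-th power of the fibre. Put $N(e)=N(\det e)$. This function is positive and continuous on $W^0$. At general points it can be computed on either $X$ or $X'$.

**Proposition 4.1.** *There are finitely many closed algebraic subsets $S_1\supset S_2\supset\cdots$ of $W$, disjoint from $W^0$, such that near every point of $W$*
$$N(e)\asymp\prod_j\ell_{S_j}.$$

We use the Hodge norm estimates in the following form.

**(F5) Norm estimates** ([CKS], [Kas]; apply [BKT, Lemma 4.7(2)] to an exterior power). Consider a polarized integral variation of Hodge structure on $(\mathbb D^*)^k$ with unipotent monodromy, and put $l_i=-\log|t_i|$. Let $v$ generate the determinant of the canonical extension of its top nonzero Hodge bundle. Near the origin, $|v|^2$ is comparable to a Laurent monomial in the $l_i$ on each sector $l_{i_1}\ge\dots\ge l_{i_k}$.

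*Proof of Proposition 4.1.* Fix $w_0\in W$. Choose coordinates $t_1,\dots,t_k$ on a small polydisc $U$ centred at $w_0$, such that the boundary is contained in $\{t_1\cdots t_k=0\}$. Put $U^\circ=\{t_1\cdots t_k\ne0\}$ and $l_i=-\log|t_i|\ge1$.

**Step 1: a Gram determinant.** Choose a section $s$ of $E$ over $U$ with $s(w_0)$ general, and write $\operatorname{div}s=mF+H$. By Bertini's theorem, $H$ is transversal to all boundary strata of $X'_{w_0}$. So in the semistable charts along this fibre, $H$ is either empty or an additional coordinate hyperplane. After shrinking $U$, the divisor of $s$ has relative normal crossings over $U^\circ$. Put
$$\Lambda=\det\Big(\int_{X'_w}\sigma_i\bar\sigma_j\,|s|^{2/m-2}\Big)=\frac1{r!}\int_{(X'_w)^r}|\det e|^2\prod_\nu|s(x^\nu)|^{2/m-2}.$$

Fix smooth metrics on $\omega_{X'/W}$ and $\mathcal O(H)$. On the $r$-fold fibre product of $X'$, let $dV$ be the induced fibrewise volume form and let $G$ be the pointwise norm of $\det e$. Let $y$ be the product, over the $r$ factors, of the norm of the equation of $H$. For $\beta>0$ and $0\le c<1$, define a function on $U^\circ$ by
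$$I(\beta,c)=\int_{(X'_w)^r}G^\beta y^{-2c}\,dV .$$
Every $\sigma_i$ vanishes along $mF$. Therefore
$$N(e)\asymp I(2/m,0),\qquad I(2,0)\lesssim\Lambda\lesssim I(2/m,1-1/m).\tag{4.1}$$

We also have $\Lambda\gtrsim1$ near $w_0$. Indeed, by Proposition 3.1 the $\sigma_i$ are linearly independent on the reduced fibre $X^{\min}_{w_0}$. So $\det e$ is nonzero at some $r$-tuple of smooth points of that fibre, and we can integrate near those points.

**Step 2: monomial bounds.** For a point $z=(x^1,\dots,x^r)$ of the fibre product, put
$$\alpha_i(z)=\sum_\nu\max\big(0,\ \#\{\text{branches of }\{t_i=0\}\text{ at }x^\nu\}-1\big).$$
Let $\mathcal A$ be the finite set of vectors $\alpha(z)$, where $z$ lies over $U$ and $G(z)\ne0$. We claim:

(a) for each $\alpha\in\mathcal A$, we have $I(2,0)\gtrsim l^\alpha$ near some point of $U$;

(b) $I(\beta,c)\lesssim\sum_{\alpha\in\mathcal A}l^\alpha$ near $w_0$.

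In a semistable chart, put $u_j=-\log|x_j|$. The fibrewise volume form is comparable to the product of three measures: Lebesgue measure on the simplices $\{u_j\ge0,\ \sum_{j\in A_i}u_j=l_i\}$, the angular measures, and Lebesgue measure in the remaining coordinates. Integrating near $z$ gives (a).

For (b), cover the fibre over $w_0$ by fibre products of $r$ charts. Each of these is an open subset of an affine toric variety. The union of the torus orbits on which $\det e$ vanishes identically is closed, and its ideal is generated by monomials. On a smaller chart we therefore have $G\lesssim\sum|\chi|$, for finitely many monomials $\chi$ vanishing on that union.

Fix one such $\chi$. Let $J_{\nu i}$ be the set of $j\in A_i$, in the $\nu$-th chart, such that $x_j^\nu$ does not divide $\chi$. The integral of $|\chi|^\beta y^{-2c}$ splits as a product. The coordinates outside the $A_i$ contribute a bounded factor, because $c<1$. The simplex indexed by $(\nu,i)$ contributes $O(l_i^{|J_{\nu i}|-1})$ if $J_{\nu i}\ne\emptyset$, and a factor exponentially small in $l_i$ otherwise.

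Let $K$ be the set of $i$ for which every $J_{\nu i}$ is nonempty. Consider the orbit on which exactly the coordinates $x_j^\nu$ with $i\in K$ and $j\in J_{\nu i}$ vanish. The integral is $O(l^{\alpha(z)})$ for any $z$ in this orbit. Since $\chi\ne0$ on the orbit, $G$ does not vanish identically on it. So $\alpha(z)\in\mathcal A$, which proves (b).

**Step 3: $\Lambda$ is comparable to a monomial on each sector.** Over $U^\circ$, the cyclic covers defined by $s$ have a simultaneous equivariant resolution. The map $\sigma\mapsto(\sigma/s)\,s^{1/m}$ identifies $E$ with one $\mu_m$-eigenspace of the bundle of holomorphic $n$-forms. Indeed, these forms are square integrable, hence holomorphic, and the proof of Lemma 2.2 shows that every form in the eigenspace arises in this way. Up to a constant, $\Lambda$ is the squared Hodge norm of $e$.

Take the rational subvariation on which $\mu_m$ acts by primitive characters. Tensor it over $\mathbb Q(\mu_m)$ with the constant polarizable Hodge structure on $\mathbb Q(\mu_m)$ that has type $(1,-1)$ at our character, type $(-1,1)$ at its conjugate, and type $(0,0)$ elsewhere (compare [vG]). Now $E$ is the entire top Hodge bundle. A base change $t_i\mapsto t_i^a$ makes the monodromy unipotent.

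By Steps 1 and 2, $1\lesssim\Lambda\lesssim(l_1\cdots l_k)^C$. So the ratio of $e$ to the generator in (F5), and the inverse of this ratio, are holomorphic functions of logarithmic growth. The ratio is therefore a unit. After shrinking $U$, it follows that $\Lambda$ is comparable to a Laurent monomial in the $l_i$ on each sector. From now on, define $\mathcal A$ using this smaller $U$.

By Griffiths positivity, $\log\Lambda$ is plurisuperharmonic. It is also bounded below. The minimum principle in each variable $t_i$ then shows that $\Lambda$ is increasing in each $l_i$, up to a uniform constant factor.

**Step 4: conclusion.** Changing the $l_i$ by bounded factors changes $\Lambda$ by a bounded factor. Together with monotonicity, (a) and (4.1), this gives $\Lambda\gtrsim l^\alpha$ near $w_0$ for every $\alpha\in\mathcal A$. By (b), $I(\beta,c)\lesssim\Lambda$ for each $\beta$ and $c$. In particular $N(e)\lesssim\Lambda$.

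Conversely, put $c=1-1/m$ and choose $a>1$ with $ac<1$. Hölder's inequality gives
$$\Lambda\lesssim I(2/m,c)\le I(2/m,0)^{1-1/a}\,I(2/m,ac)^{1/a}\lesssim N(e)^{1-1/a}\Lambda^{1/a}.$$
Hence $N(e)\asymp\Lambda$.

For $K\subset\{1,\dots,k\}$, define an integer $d_K$ by requiring $\Lambda\asymp R^{d_K}$ when $l_i=R\to\infty$ for $i\in K$ and the other $l_i$ are fixed. Then $d_\emptyset=0$, and $d_K$ increases with $K$. Put
$$S_j=\bigcup_{d_K\ge j}\{t_i=0\text{ for all }i\in K\}.$$
On the sector $l_1\ge\dots\ge l_k$, write $d_i=d_{\{1,\dots,i\}}$. The monomial comparable to $\Lambda$ there must be $\prod_i l_i^{d_i-d_{i-1}}$. For nonempty $S_j$, we have on this sector
$$\ell_{S_j}\asymp\max_{d_K\ge j}\ \min_{i\in K}l_i=l_{i(j)},\qquad\text{where } i(j)=\min\{i:d_i\ge j\}.$$
So $\prod_j\ell_{S_j}\asymp\Lambda$. The other sectors are treated in the same way.

Finally, the number $d(w)=\#\{j:w\in S_j\}$ is intrinsic: along a general arc through $w$ with parameter $u$, we have $N(e)\asymp|\log|u||^{d(w)}$. So the local sets $S_j$ glue to closed analytic subsets of $W$, which are algebraic by Chow's theorem. They miss $W^0$ because $N(e)$ is continuous there. ∎

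## 5. The singularities descend

Let $\pi:W\to Y$ be the contraction, with connected fibres, defined by the semiample bundle $\lambda$. Write $\lambda^a=\pi^*A$ with $A$ very ample.

**Proposition 5.1.** *Each $S_j$ equals $\pi^{-1}(Y_j)$ for a closed algebraic subset $Y_j\subset Y$.*

**(F6) Positivity of direct images** [BP, PT, HPS]. For a family over a complex manifold, let $B=\sup\{|\sigma|^{2/m}:N(\sigma)\le1\}$ be the fibrewise Narasimhan–Simha volume form. Then $h(\sigma)=\int|\sigma|^2B^{1-m}$ is a semipositively curved singular Hermitian metric on $f_*\omega^m$. In particular, its determinant has plurisubharmonic weights.

**Lemma 5.2.** *The bundle $\lambda$ has a singular metric on $W$ whose local weights $\varphi$ are plurisubharmonic and satisfy*
$$\varphi=-m\sum_j\log\ell_{S_j}+O(1).$$

*Proof.* We work over $W^0$, and first compare $h$ with $N$, using constants that depend only on $r$ and $m$.

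Choose a basis $\sigma_i$ with $N(\sigma_i)=1$ whose determinant is maximal. Every $\sigma$ with $N(\sigma)\le1$ has coordinates of modulus at most one in this basis. So $B\le\sum|\sigma_i|^{2/m}$, and $\int B\le r$. The inequality $|\sigma|^{2/m}\le N(\sigma)B$ and Hölder's inequality now give
$$h(\sigma)\le N(\sigma)^m\le r^{m-1}h(\sigma).$$

For an $h$-orthonormal basis $\sigma_i$ it follows that $N(\sum c_i\sigma_i)\asymp\sum|c_i|^{2/m}$. Expand the determinant along one column and integrate the corresponding variable. Repeating this $r$ times gives $N(\sigma_1\wedge\dots\wedge\sigma_r)\asymp1$. Thus $(\det h)(e)\asymp N(e)^m$.

By (F6) and Proposition 4.1, $\varphi=-\log(\det h)(e)$ has the stated properties on $W^0$. It is locally bounded above on $W$, so it extends plurisubharmonically. ∎

*Proof of Proposition 5.1.* The fibres of $\pi$ are connected. So it suffices to show that $d(w)=\#\{j:w\in S_j\}$ is constant on each irreducible component $\Gamma$ of a fibre. The bundle $\lambda^a$ is trivial near $\Gamma$, so we may regard $\varphi$ as a plurisubharmonic function there. If $\Gamma=W$, then $\varphi$ is constant and all $S_j$ are empty.

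Otherwise, choose a smooth modification of $W$ containing a smooth prime divisor $\Theta$ that maps onto $\Gamma$. Let $d_0$ be the generic value of $d$ on $\Gamma$. For $x\in\Theta$, define
$$u(x)=\limsup_{w\to x,\ w\notin\Theta}\Big(\varphi(w)+md_0\log\big|\log\operatorname{dist}(w,\Theta)\big|\Big).$$

For $j\le d_0$ we have $\ell_{S_j}\gtrsim\ell_\Theta$, and the two are comparable near a general point of $\Theta$. For $j>d_0$, the function $\ell_{S_j}$ is bounded near a general point of $\Theta$. By Lemma 5.2, $u$ is bounded above, is finite at general points, and equals $-\infty$ over $\Gamma\cap S_{d_0+1}$.

In local coordinates $(z,t)$ with $\Theta=\{t=0\}$,
$$u(z)=\lim_{\epsilon\downarrow0}\Big[\sup_{0<|t|<\epsilon}\big(\varphi(z,t)+md_0\log|\log|t||\big)\Big]^*,$$
where $*$ denotes upper semicontinuous regularization. This is a decreasing limit of plurisubharmonic functions of $z$. So $u$ is plurisubharmonic on the compact connected manifold $\Theta$, and hence constant. Therefore $\Gamma\cap S_{d_0+1}=\emptyset$. ∎

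## 6. Proofs of the main results

**Lemma 6.1.** *Fix closed algebraic subsets $T_1,\dots,T_q\subset\mathbb P^M$ and constants $c_1,c_2,c_3\ge0$. Let $g:\mathbb D\to\mathbb P^M\setminus\bigcup T_j$ be holomorphic, with a holomorphic lift $G:\mathbb D\to\mathbb C^{M+1}\setminus\{0\}$. Suppose there is a function $u$ such that $u-c_1\log(1-|t|^2)$ is subharmonic and*
$$\Big|u+\log|G|^2-c_2\sum_j\log(\ell_{T_j}\circ g)\Big|\le c_3 .$$
*Then $|g'(0)|_{FS}$ is bounded by a constant that depends only on the fixed data.*

*Proof.* Let $\langle\cdot\rangle$ denote the mean over $|t|=\frac12$. Put $\ell_j=\ell_{T_j}\circ g$ and
$$T=\langle\log|G|^2\rangle-\log|G(0)|^2\ \ge0 .$$
Since $\langle u\rangle\ge u(0)-c_1\log\frac43$, we have
$$T\le c_1\log\tfrac43+2c_3+c_2\sum_j\big(\langle\log\ell_j\rangle-\log\ell_j(0)\big).$$

Let $T_j$ be cut out by forms $P_i$ of degree $b_j$. The function $\log\sum|P_i\circ G|^2$ is subharmonic, so $\langle\ell_j\rangle\le\ell_j(0)+b_jT$. Since the logarithm is concave and $\ell_j(0)\ge1$,
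$$T\le c_1\log\tfrac43+2c_3+c_2\sum_j\log(1+b_jT).$$
Hence $T$ is bounded, however close $g(0)$ is to the sets $T_j$.

Multiply $G$ by a zero-free holomorphic function so that $|G|=1$ on $|t|=\frac12$. Then $|G(0)|=e^{-T/2}$, and $|G'(0)|\le2$ by Cauchy's estimate. Thus $|g'(0)|_{FS}\le2e^{T/2}$. ∎

### Proof of Theorem A

**The maps $\Phi_m$.** Write $\lambda$ also for $\det f_*\omega^m_{X/V}$, and give it the metric $\|e\|^2=N(e)^m$. Let $W^0\to V'\to V$ be the Stein factorization, and let $\delta$ be the degree of $V'\to V$. Elements of $H^0(Y,A)$ descend to sections of $\lambda^a$ on $V'$, so $\pi$ induces a morphism $\pi':V'\to Y$.

For $v\in V$, list its preimages $v_1,\dots,v_\delta\in V'$ with multiplicity. Since $V$ is normal, the norm
$$\sigma\longmapsto\prod_{\nu=1}^\delta\sigma(v_\nu)$$
is a polynomial of degree $\delta$ on $H^0(Y,A)$ with coefficients $\tau_0,\dots,\tau_M\in H^0(V,\lambda^{a\delta})$. These coefficients have no common zero. Put $\Phi_m=[\tau_0:\dots:\tau_M]$.

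Thus $\Phi_m(v)=c(\pi'v_1,\dots,\pi'v_\delta)$, where $c:Y^\delta\to\mathbb P^M$ multiplies linear forms. The fibres of $c$ are the orbits of the symmetric group. Let $T_{j,b}$ be the image under $c$ of the set of tuples with at least $b$ entries in $Y_j$, for $1\le b\le\delta$. By Propositions 4.1 and 5.1, $\Phi_m(V)$ misses every $T_{j,b}$.

By (1.1), $\ell_{T_{j,b}}(\Phi_m(v))$ is comparable to the $b$-th largest of the numbers $\ell_{Y_j}(\pi'v_\nu)$. The norm of a product of $\delta$ linear forms is comparable to the product of their norms. So Propositions 4.1 and 5.1 give, uniformly on $V$,
$$\sum_i\|\tau_i(v)\|^2\asymp\prod_{\nu,j}\ell_{Y_j}(\pi'v_\nu)^{am}\asymp\prod_{j,b}\ell_{T_{j,b}}(\Phi_m(v))^{am}.\tag{6.1}$$

**The Lipschitz bound.** Let $\gamma:\mathbb D\to V$ be holomorphic, and let $e$ be a frame of $\gamma^*\lambda$. Write $\gamma^*\tau_i=G_ie^{a\delta}$, and put $u=a\delta m\log N(e)$.

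Theorem D, applied to $\det e$ on the $r$-fold fibre product of the pulled-back family, gives the subharmonicity hypothesis of Lemma 6.1. Estimate (6.1) gives the other hypothesis. The constants do not depend on $\gamma$. Composing with automorphisms of $\mathbb D$, we obtain
$$|(\Phi_m\circ\gamma)'(t)|_{FS}\le\frac C{1-|t|^2}.\tag{6.2}$$
Hence $\Phi_m$ is Lipschitz for $d_V$.

**Contracted curves.** Choose $m_0$ so that all of the above holds, and $R^ip_*\mathcal O(mL)=0$ for $i>0$, whenever $m$ is a positive multiple of $m_0$. Let $\Phi$ be the Segre product of $\Phi_{m_0},\Phi_{2m_0},\dots,\Phi_{(n+2)m_0}$. It satisfies assertion (1).

Let $C\subset V$ be an irreducible curve. Choose a smooth curve mapping to $W^0$ and dominating $C$, and apply §§3–4 to the family over that curve. This gives a smooth projective curve $B$, a morphism $\beta:B\to W$, and a semistable model over $B$ with direct images $E_m^B$.

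A line bundle with a metric on an open part of $B$ has at most one extension to $B$ in which the norms of local frames and of their duals grow at most like powers of logarithms. Therefore Proposition 4.1 and (6.1) give two identities:
$$\deg_B\Phi_m=a\delta\deg\beta^*\lambda_m,\qquad \deg\beta^*\lambda_m=\deg E_m^B .$$
The first holds for every positive multiple $m$ of $m_0$, and the second for all sufficiently divisible $m$. By Riemann–Roch on $Z\times_WB$, the function $P(m)=\deg\beta^*\lambda_m$ is a polynomial of degree at most $n+1$ on the multiples of $m_0$. Thus $\Phi$ contracts $C$ if and only if $P=0$.

Suppose the family over $C$ is birationally isotrivial. Then $E^B_m$ becomes trivial on a finite cover, so $P=0$.

Otherwise, Kawamata's theorem [Ka2, Theorem 1.1] gives an integer $b$ with $\deg E_b^B>0$. On a finite cover, $E^B_b$ then has a line subsheaf of positive degree. The $j$-th power of this subsheaf maps nontrivially to the pull-back of $E^B_{jb}$, which is nef [Ka1]. So $\deg E^B_{jb}>0$ for all $j\ge 1$, and $P\neq0$. This proves (2). ∎

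### Hyperbolic embedding

**Lemma 6.2.** *Let $V$ be a dense open subset of a projective variety $V^*$. Let $\Phi:V^*\to\mathbb P^M$ be a finite morphism whose restriction to $V$ is Lipschitz for $d_V$. Then $V$ is hyperbolically embedded in $V^*$.*

*Proof.* Suppose $x_j\to x$, $y_j\to y$ and $d_V(x_j,y_j)\to0$. Short chains of discs give compact connected sets $K_j$ containing $x_j$ and $y_j$, with $\operatorname{diam}\Phi(K_j)\to0$. A Hausdorff limit of a subsequence is a connected subset of a fibre of $\Phi$, and it contains $x$ and $y$. The fibre is finite, so $x=y$. ∎

*Proof of Corollary B.* We first check the assertion about $P_h$. Birational smooth minimal models are isomorphic in codimension one. Suppose two polarized ones have polarizations whose strict transforms on a fixed model are numerically equivalent. Then the birational map between them takes an ample divisor to an ample divisor, so it is an isomorphism. A birational class therefore contributes only countably many points to $P_h$. Hence a quasi-finite moduli map excludes birationally isotrivial curves.

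In the absence of such curves, $\Phi$ is quasi-finite by Theorem A. By Zariski's main theorem, $V$ is a dense open subset of a variety $V^*$ that is finite over $\mathbb P^M$. Lemma 6.2 gives the hyperbolic embedding, and hence (1). Assertion (2) is Kiernan's extension theorem for hyperbolically embedded spaces [Kob, §6.3].

For (3), estimate (6.2) and Gauss–Bonnet bound the degree of all morphisms from a fixed smooth curve to $V$. By [JLSZ, Theorem D], such boundedness together with Kobayashi hyperbolicity implies finiteness of pointed maps. ∎

*Proof of Theorem C.* Vector bundles on $\mathbb D$ are trivial. So every family in question is induced by a holomorphic map to a fixed reduced Hilbert scheme $H_0$ of pluricanonically embedded manifolds. Put $H_{i+1}=\operatorname{Sing}H_i$. A disc contained in $H_i$ but not in $H_{i+1}$ lifts to the normalization of a component of $H_i$. It therefore suffices to prove (1) for discs in each of finitely many normal varieties $V$.

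For such a $V$, the morphism $Z\to W$ of §3 is a stable family. By (F3), for suitable $m$ and $a$, the bundle $\lambda_m^a$ is the pull-back of a very ample bundle $A_0$ on $\overline M$. Thus $W\to\overline M$ factors through $Y$, and the sections of $A_0$ form a base-point-free linear system on $Y$.

Restricting polynomials on $H^0(Y,A)$ to these sections defines a linear projection of $\mathbb P^M$. This projection is regular near the compact set $c(Y^\delta)\supset\Phi_m(V)$. All the points $\pi'v_\nu$ lie over the moduli point of $v$. So the composite of $\Phi_m$ with the projection is the moduli map followed by the $\delta$-th Veronese embedding of $(\overline M,A_0)$. Any two projective embeddings of $\overline M$ induce comparable metrics, so (6.2) proves (1).

For (2), assertion (1) shows that the composites of the moduli map with holomorphic discs form a normal family. A holomorphic map to a compact complex space with this property extends across any normal crossing divisor [JK].

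Assertion (3) follows from (1) and Lemma 6.2. ∎

## References

[ALT] K. Adiprasito, G. Liu, M. Temkin, *Semistable reduction in characteristic 0*, arXiv:1810.03131.

[Amb] F. Ambro, *Shokurov's boundary property*, J. Differential Geom. 67 (2004).

[BFMT] B. Bakker, S. Filipazzi, M. Mauri, J. Tsimerman, *Baily–Borel compactifications of period images and the b-semiampleness conjecture*, arXiv:2508.19215.

[BKT] B. Bakker, B. Klingler, J. Tsimerman, *Tame topology of arithmetic quotients and algebraicity of Hodge loci*, J. Amer. Math. Soc. 33 (2020).

[Bor] A. Borel, *Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem*, J. Differential Geom. 6 (1972).

[BP] B. Berndtsson, M. Păun, *Bergman kernels and the pseudoeffectivity of relative canonical bundles*, Duke Math. J. 145 (2008).

[BPW] B. Berndtsson, M. Păun, X. Wang, *Algebraic fiber spaces and curvature of higher direct images*, arXiv:1704.02279.

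[CKS] E. Cattani, A. Kaplan, W. Schmid, *Degeneration of Hodge structures*, Ann. of Math. 123 (1986).

[D1] Y. Deng, *On the hyperbolicity of base spaces for maximally variational families of smooth projective varieties*, J. Eur. Math. Soc. 24 (2022).

[D2] Y. Deng, *Big Picard theorem for moduli spaces of polarized manifolds*, arXiv:1912.11442.

[DLSZ] Y. Deng, S. Lu, R. Sun, K. Zuo, *Picard theorems for moduli spaces of polarized varieties*, arXiv:1911.02973.

[Fuj] O. Fujino, *Direct images of relative pluricanonical bundles*, arXiv:1409.7437.

[HPS] C. Hacon, M. Popa, C. Schnell, *Algebraic fiber spaces over abelian varieties: around a recent theorem by Cao and Păun*, arXiv:1611.08768.

[HX] C. Hacon, C. Xu, *Existence of log canonical closures*, Invent. Math. 192 (2013).

[JK] J. Joseph, M. Kwack, *Extension and convergence theorems for families of normal maps in several complex variables*, Proc. Amer. Math. Soc. 125 (1997).

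[JLSZ] A. Javanpeykar, S. Lu, R. Sun, K. Zuo, *Finiteness of pointed maps to moduli spaces of polarized varieties*, arXiv:2310.06784.

[Ka1] Y. Kawamata, *Kodaira dimension of algebraic fiber spaces over curves*, Invent. Math. 66 (1982).

[Ka2] Y. Kawamata, *Minimal models and the Kodaira dimension of algebraic fiber spaces*, J. Reine Angew. Math. 363 (1985).

[Kas] M. Kashiwara, *The asymptotic behavior of a variation of polarized Hodge structure*, Publ. RIMS 21 (1985).

[Kob] S. Kobayashi, *Hyperbolic Complex Spaces*, Springer, 1998.

[Kol] J. Kollár, *Families of Varieties of General Type*, Cambridge University Press, 2023.

[KP] S. Kovács, Z. Patakfalvi, *Projectivity of the moduli space of stable log-varieties and subadditivity of log-Kodaira dimension*, J. Amer. Math. Soc. 30 (2017).

[PT] M. Păun, S. Takayama, *Positivity of twisted relative pluricanonical bundles and their direct images*, J. Algebraic Geom. 27 (2018).

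[PTW] M. Popa, B. Taji, L. Wu, *Brody hyperbolicity of base spaces of certain families of varieties*, Algebra Number Theory 13 (2019).

[PX] Z. Patakfalvi, C. Xu, *Ampleness of the CM line bundle on the moduli space of canonically polarized varieties*, Algebr. Geom. 4 (2017).

[Sch] G. Schumacher, *Moduli of canonically polarized manifolds, higher order Kodaira–Spencer maps, and an analogy to Calabi–Yau manifolds*, arXiv:1702.07628.

[Siu] Y.-T. Siu, *Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type*, in Complex Geometry, Springer, 2002.

[TY1] W.-K. To, S.-K. Yeung, *Finsler metrics and Kobayashi hyperbolicity of the moduli spaces of canonically polarized manifolds*, Ann. of Math. 181 (2015).

[TY2] W.-K. To, S.-K. Yeung, *Augmented Weil–Petersson metrics on moduli spaces of polarized Ricci-flat Kähler manifolds and orbifolds* (2018).

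[vG] B. van Geemen, *Half twists of Hodge structures of CM-type*, J. Math. Soc. Japan 53 (2001).

[VZ] E. Viehweg, K. Zuo, *On the Brody hyperbolicity of moduli spaces for canonically polarized manifolds*, Duke Math. J. 118 (2003).

[WX] X. Wang, C. Xu, *Nonexistence of asymptotic GIT compactification*, Duke Math. J. 163 (2014).
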